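\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[No new singularities in flows of Hele-Shaw type]{Lipschitz graphs develop no new singularities in one and two phase flows of Hele-Shaw type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one and two phase flows of Hele-Shaw type, with fully nonlinear operators in the phases, whose initial free boundary is a graph over $\R^d$. The well-posedness theorem of Chang-Lara, Guillen and Schwab is shown to hold without rotational invariance, and without assuming that the free boundary remains a graph. Suppose also that the initial graph is Lipschitz, with any constant, and that the velocity vanishes when both fluxes do. Then at positive times the free boundary is $C^{1,\alpha}$ and classical outside a closed null set. This set consists of points of non-differentiability of the initial graph that have not yet moved. It shrinks in time and disappears in finite time. It is empty from the start if the initial graph is differentiable, or has slope at most $\sqrt{\lambda/(d\Lambda)}$. Examples show that these statements are sharp.
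\end{abstract}

\maketitle

\section{Introduction}

This paper is about the regularity of free boundaries of Hele-Shaw type. We write $X=(x,y)\in\R^d\times\R$ and consider functions $U(X,t)$ on the strip $0<y<L$, equal to $1$ on $\{y=0\}$ and to $-1$ on $\{y=L\}$, that solve
\begin{equation}\label{FB}
\begin{cases}
F_1(D^2U,\nabla U)=0&\text{in }\{U>0\},\\
F_2(D^2U,\nabla U)=0&\text{in }\{U<0\},\\
V=G(\partial^+U,\partial^-U,\nu)&\text{on }\partial\{U>0\}.
\end{cases}
\end{equation}
Here $\nu$ and $V$ are the outer normal and normal velocity of $\{U>0\}$, and $\partial^\pm U\ge0$ are the slopes of $|U|$ on the two sides of the free boundary. The model case is $F_1=F_2=\Delta$ with $G(a,b,\nu)=a-b$. We also allow the one phase problem, in which $L=\infty$ and $U=0$ above the free boundary.

Chang-Lara, Guillen and Schwab \cite{CGS} showed that when the free boundary is the graph of a function $f(\cdot,t)$, the problem becomes a nonlocal parabolic equation
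\begin{equation}\label{PE}
\partial_tf=J(f)\ \text{ in }\R^d\times(0,\infty),\qquad f(\cdot,0)=f_0 .
\end{equation}
Their main theorem gives existence, uniqueness and the preservation of a modulus of continuity. It assumes that the $F_i$ are rotationally invariant in the Hessian, that $G$ does not depend on $\nu$, and that the free boundary is a graph at all times. We remove these three assumptions. Our main purpose is to show how much regularity the flow gains. The assumptions and definitions used in the statements are in Section \ref{sec:def}.

\begin{theorem}\label{main}
Let $F_1,F_2,G$ satisfy assumptions (a) and (b), and let $f_0$ be uniformly continuous with $0<\inf f_0\le\sup f_0<L$.
\begin{enumerate}[(i)]
\item Equation \eqref{PE} has a unique viscosity solution $f$, and $f(\cdot,t)$ has every modulus of continuity that $f_0$ has. The free boundary of any viscosity solution of \eqref{FB} that starts from the graph of $f_0$ is the graph of $f$.
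\end{enumerate}
Assume also (c), and that $f_0$ is Lipschitz, with any constant. Then there are closed sets $\Sigma(t)\subset\R^d$, nonincreasing in $t>0$, with the following properties.
\begin{enumerate}[(i)]\setcounter{enumi}{1}
\item Near every $(x,t)$ with $x\notin\Sigma(t)$, the function $f$ is $C^{1,\alpha}$ in space and time, $U(\cdot,t)$ is $C^{1,\alpha}$ up to the free boundary from each side, and \eqref{FB} holds classically.
\item If $x\in\Sigma(t)$ and $0\le s<t$, then $f(x,s)=f_0(x)$ and $f(\cdot,s)$ is not differentiable at $x$. In particular $\Sigma(t)$ has measure zero, and it is empty if $f_0$ is differentiable.
\item $\Sigma(t)$ is empty for large $t$. It is empty for all $t>0$ if $\operatorname{Lip}f_0\le K_*:=\sqrt{\lambda/(d\Lambda)}$.
\end{enumerate}
\end{theorem}

The singular set can be described exactly. Let
\[
m(x,r,t)=|U(x,f(x,t)-r,t)|+|U(x,f(x,t)+r,t)|.
\]

\begin{theorem}\label{crit}
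In the setting of Theorem \ref{main}(ii)--(iv) there are $T_*,r_*>0$ such that
\begin{equation}\label{Sigma}
\Sigma(t)=\Big\{x:\ \int_0^tm(x,r,s)\,ds\le T_*r^2\ \text{ for all }r\le r_*\Big\}.
\end{equation}
If this inequality fails for some $r\le r_*$, then $[\nabla f(\cdot,t)]_{C^\alpha(B_{r/2}(x))}\le Cr^{-\alpha}$. The constants $T_*$, $C$, $\alpha$ depend only on $d$, the constants in (a)--(c), and a bound for $\operatorname{Lip}f_0$.
\end{theorem}

\begin{rem}
One would like to say that Lipschitz graphs become $C^{1,\alpha}$ at once. Section \ref{sec:ex} shows that this is false for every problem in our class, including the two phase ones. It also shows that $K_*$ cannot be increased, and that if $G(0,0,\nu)\neq0$ then smooth graphs can develop singularities.
\end{rem}

\begin{rem}
For the one phase problem with the Laplacian and $V=|\nabla U|$, conclusions like (ii)--(iv) are available through the obstacle problem \cite{AK}, and we claim no novelty there. For two phases, the closest result we know is that of Abedin and Schwab \cite{AS}. It treats linear operators, and it assumes that $f(\cdot,t)$ stays bounded in $C^{1,\mathrm{Dini}}$ at all times. Parts (ii)--(iv) appear to be new for two phases even when $F_1=F_2=\Delta$, $G=a-b$ and $f_0$ is smooth. For one phase they appear to be new when $F_1$ or $G$ is nonlinear.
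\end{rem}

\subsection{A note on the method}
At scale $r$ the free boundary moves with speed about $m(x,r,t)/r$. Each scale therefore has its own clock, $r^{-2}m\,dt$. If the clocks at a point stay bounded as $r\to0$, the point has not moved. Otherwise a blow-up in these clocks gives an ancient Lipschitz flow. We prove that such flows are planar (Section \ref{sec:anc}) and that flat free boundaries are $C^{1,\alpha}$ (Section \ref{sec:flat}). Both steps rest on a Harnack inequality for the level sets of $U$ (Section \ref{sec:har}). This inequality needs the speed to be nondegenerate, which is not known at small scales. We get around this by following a point of nearly extremal slope from small scales to large ones, and using the inequality only at scales already known to be regular.

\section{Assumptions and definitions}\label{sec:def}

\subsection{Assumptions}
Let $\M^\pm$ be the Pucci operators with constants $\lambda\le\Lambda$.
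\begin{enumerate}[(a)]
\item $F_i(0,0)=0$, and
\[\M^-(A-A')-\Lambda|P-P'|\le F_i(A,P)-F_i(A',P')\le\M^+(A-A')+\Lambda|P-P'|.\]
\item $G(a,b,\nu)$ is continuous on $[0,\infty)^2\times\mathbb S^d$ and Lipschitz in $(a,b)$, with $0<\lambda_0\le\partial_aG\le\Lambda_0$. In the two phase case, $L<\infty$ and $\lambda_0\le-\partial_bG\le\Lambda_0$. In the one phase case, $G$ does not depend on $b$.
\item $G(0,0,\nu)=0$, and $|G(a,b,\nu)-G(a,b,\nu')|\le\Lambda_0(a+b)|\nu-\nu'|$.
\end{enumerate}
No convexity, homogeneity or smoothness of $F_i$ is assumed.

\subsection{Definitions}
A function is \emph{admissible} if its values lie in a compact subset of $(0,L)$, on bounded time intervals if it depends on time. For an admissible Lipschitz $f$, let $U_f$ be the bounded solution of the two elliptic equations in $D^+_f=\{0<y<f\}$ and $D_f^-=\{f<y<L\}$ that vanishes on the graph of $f$ and has the given values at $y=0,L$. When the limits exist, put
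\[
p^\pm_f(x)=\lim_{s\downarrow0}\frac{|U_f(x,f(x)\mp s)|}{s}.
\]
With $\la q\ra=\sqrt{1+|q|^2}$, the operator in \eqref{PE} is
\[
J(f,x)=H\big(p_f^+(x),p_f^-(x),\nabla f(x)\big),\qquad
H(a,b,q)=\la q\ra\,G\Big(\la q\ra a,\la q\ra b,\frac{(-q,1)}{\la q\ra}\Big).
\]

\begin{definition}
A test function is an admissible $\phi(x,t)$ that is bounded in $C^{1,1}(\R^d)$ for each $t$, uniformly, and is $C^1$ in $t$. An admissible upper semicontinuous $f$ is a subsolution of \eqref{PE} if $\partial_t\phi(x_0,t_0)\le J(\phi(\cdot,t_0),x_0)$ whenever $t_0>0$ and a test function $\phi$ satisfies $\phi\ge f$ on $\R^d\times(t_0-\tau,t_0]$, with equality at $(x_0,t_0)$. Supersolutions are defined symmetrically, and a solution is both.
\end{definition}

By Lemma \ref{J} and the usual approximation arguments, the notion is unchanged if we use smooth test functions or two-sided time intervals.

For \eqref{FB} we use the viscosity solutions of \cite[Section 9.1]{CGS}. Their defining property concerns a smooth moving hypersurface that touches $\{U>0\}$ from outside (inside). At the contact point its velocity must be at most (at least) the value of $G$ given by its own Dirichlet problems. Taking closures in space-time, put
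\begin{equation}\label{heights}
\overline f=\max\big\{y:(x,y,t)\in\overline{\{U>0\}}\big\},\qquad
\underline f=\min\big\{y:(x,y,t)\in\overline{\{U\le0\}}\big\}.
\end{equation}
We say that $U$ \emph{starts from the graph of} $f_0$ if $\overline f$ and $\underline f$ are admissible and equal $f_0$ at $t=0$.

\subsection{Notation and elliptic estimates}
The vertical unit vector is $e_y$. We write $A\sim B$ if $c\le A/B\le C$. Solutions of $F_i=0$, their differences, and their directional derivatives satisfy
\[\M^+(D^2u)+\Lambda|\nabla u|\ge0\ge\M^-(D^2u)-\Lambda|\nabla u|.\]
We use the following standard facts \cite{CC,Tr,LWZ}. Functions in this class satisfy the maximum principle, the Harnack and weak Harnack inequalities, and H\"older estimates up to a Lipschitz boundary on which they vanish. They satisfy the Lipschitz (respectively Hopf) estimate at boundary points with an exterior (respectively interior) tangent $C^{1,\gamma}$ surface. Solutions of $F_i=0$ satisfy $C^{1,\alpha}$ estimates in the interior, and up to any $C^{1,\gamma}$ part of the boundary on which they vanish. The H\"older estimate and the maximum principle give, for Lipschitz $f$ and $g$,
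\begin{equation}\label{Ucont}
\|U_f-U_g\|_{L^\infty}\le C\|f-g\|^\alpha_{L^\infty}.
\end{equation}

\section{Three examples}\label{sec:ex}

The examples use the comparison theorem of Section \ref{sec:comp}. The first two also use the following barrier, in the spirit of \cite{KLV,ACS}.

\begin{lemma}\label{wait}
Assume (a)--(c). Let $f_0$ and $\zeta$ be Lipschitz, smooth away from $0$, and constant outside a ball. Let $\zeta>0$ away from $0$, and let $\zeta=|x|$ and $|D^2f_0|\le C/|x|$ near $0$. Suppose that $|U_{f_0+s\zeta}(X)|\le C|X-(0,f_0(0))|^2$ for $|s|\le s_0$. Then $|f-f_0|\le Ct\zeta$ for small $t$.
\end{lemma}

\begin{proof}
The boundary gradient estimate at scale $|x|$ gives $p^\pm_{f_0+s\zeta}\le C\zeta$ for $x\ne0$. By Hopf's lemma, no test function touches $f_0+s\zeta$ from below at $x=0$. Since $H\le Cp^+$, the function $f_0+C't\zeta$ is a supersolution for large $C'$, as long as $C't\le s_0$. In the two phase case $f_0-C't\zeta$ is a subsolution for the same reasons. In the one phase case $f_0$ itself is a subsolution.
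\end{proof}

\subsection{The slope $K_*$ is optimal}
Take the one phase problem with $F_1=\M^-$, which is a multiple of the Laplacian when $\lambda=\Lambda$. Let $K>K'>K_*$, and let $f_0$ have Lipschitz constant $K$ and equal $1-K|x|$ near $0$. The function $(y-1)^2-K'^2|x|^2$ is a supersolution. Near the vertex a multiple of it dominates $U_{f_0+s\zeta}$, for small $s$. By Lemma \ref{wait} the corner persists for a positive time.

\subsection{Singularities can wait in both phases}
Take any $d$, $F_i$ and $G$ satisfying (a)--(c). Let $f_0=b+A|x|\sin(A^2\log|x|)$ near $0$, with $b\in(0,L)$ and $A$ large. Let $|s|\le1$, let $r$ be small, and let $|X-(0,b)|=r$. The ball $B_{10r/A}(X)$ contains a ball of one quarter the radius on which $A|x|\ge5r$ and $|y-b|\le2r$. In the smaller ball the sine oscillates many times. Points where it exceeds $3/4$ lie below the graph of $f_0+s\zeta$, and points where it is less than $-3/4$ lie above. So each side of the graph fills a fraction of $B_{10r/A}(X)$ that does not depend on $A$. By the weak Harnack inequality, $M(r)=\sup_{B_r(0,b)}|U_{f_0+s\zeta}|$ satisfies
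\[M(r)\le(1-c)M(r+20r/A).\]
Hence $M(r)\le Cr^2$ if $A$ is large. By Lemma \ref{wait}, $f(\cdot,t)$ is not differentiable at $0$ for small $t$.

\subsection{Singularities can form if $G(0,0,\nu)\ne0$}
Take the one phase problem with $F_1=\Delta$ and $G=a-\kappa$. Let $\phi$ be admissible, smooth away from $0$ and constant outside $B_2$, with $\phi=2-|x|$ in $B_1$ and $\phi\le1$ outside $B_1$. Let $\zeta$ be a cutoff supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$. For $0\le s\le2s_0$, with $s_0$ small, the subgraph of $\phi-s\zeta$ has uniform exterior balls, so $p^+\le C$. Also $\la\nabla(\phi-s\zeta)\ra\ge4/3$ in $B_{1/2}\setminus\{0\}$. For large $\kappa$, then, $\phi-\frac65\kappa t\zeta$ is a supersolution up to time $T=s_0/\kappa$.

Choose a smooth $f_0\le\phi$ with $f_0(0)>2-s_0/5$. By comparison, $\max f(\cdot,T)\le2-\frac65s_0$. If $f$ were $C^1$, it would satisfy $\partial_tf\ge-\kappa\la\nabla f\ra$ pointwise. That would give $\max f(\cdot,T)\ge f_0(0)-s_0$, a contradiction.

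\section{Background}

Viscosity solutions of the one phase Hele-Shaw problem were introduced by Kim \cite{Ki}. King, Lacey and V\'azquez \cite{KLV} showed that acute corners persist. Choi, Jerison and Kim \cite{CJK,CJK2} proved immediate regularization when the initial Lipschitz constant is small. Zhang \cite{Zh} proved $C^1$ regularity in the presence of a source and a drift, assuming a small Lipschitz constant and nondegeneracy. For the classical problem the time integral of $U$ solves an obstacle problem. Alazard and Koch \cite{AK} used this to obtain global smooth solutions, eventual analyticity and waiting times; see also \cite{CKM}. That reduction is not available for \eqref{FB} in general.

For two phases, Athanasopoulos, Caffarelli and Salsa \cite{ACS} treated Lipschitz free boundaries in the Stefan problem under a nondegeneracy condition, and showed that some such condition is needed. For \eqref{FB}, the conditional estimate of \cite{AS} comes from the regularity theory of integro-differential equations. Well-posedness results for related problems appear in \cite{STT,STT2,TZ}.

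Several ideas below are borrowed. Lemma \ref{bulk} is a version of Caffarelli's sup-convolution with variable radius \cite{Ca}, which Wang \cite{Wa} and Feldman \cite{Fe} extended to homogeneous fully nonlinear operators. We dispense with homogeneity by the method of Ishii and Lions \cite{IL}. The barrier in time in Proposition \ref{harnack} follows Silvestre \cite{Si}. Section \ref{sec:flat} follows the improvement of flatness scheme of De Silva \cite{DS}. That scheme was carried out for the one phase Hele-Shaw problem by Chang-Lara and Guillen \cite{CG}, who also worked with differences of level sets, and for the one phase Stefan problem in \cite{DFS}. Rescaling time by the size of $U$ is already done in \cite{CJK}.

\section{The comparison theorem}\label{sec:comp}

In this section we assume only (a) and (b). In \cite{CGS}, rotational invariance is used to prove that $J$ is Lipschitz. For the comparison theorem, continuity of $J$ is enough.

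\begin{lemma}\label{J}
(i) Let $f\le g+c$ be admissible and Lipschitz, with $c\ge0$. Then $U_f(x,y+c)\le U_g(x,y)$ where both are defined. If also $f,g\in C^{1,1}$ and $f(x)=g(x)+c$, then $J(f,x)\le J(g,x)$.

(ii) Let $f_k$ be bounded in $C^{1,1}$, with values in a fixed compact subset of $(0,L)$. If $f_k\to f$ locally uniformly and $x_k\to x$, then $J(f_k,x_k)\to J(f,x)$.
\end{lemma}

\begin{proof}
Part (i) is the comparison principle in each phase, together with the monotonicity of $H$. In (ii) the $U_{f_k}$ are bounded in $C^{1,\alpha}$ up to the graph from each side. By stability and uniqueness they converge to $U_f$, and so do their gradients on the graph.
\end{proof}

\begin{theorem}\label{comp}
Let $f$ be a subsolution and $g$ a supersolution, with $f(\cdot,0)\le f_0$ and $g(\cdot,0)\ge g_0$, where $f_0,g_0$ are admissible and uniformly continuous. Then $f-g\le M:=\sup(f_0-g_0)^+$.
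\end{theorem}

\begin{proof}
Work on $[0,T]$. Fix a smooth admissible $\chi:\R\to(0,L)$ with $0\le\chi'\le1$ that is the identity near the ranges of $f$ and $g$. Composing with $\chi$ turns the functions below into test functions without affecting contact.

Let $\phi_0\ge f_0$ be smooth with bounded derivatives. Suppose $f-\phi_0-Ct-\kappa\la x\ra$ had a positive maximum $c$. Testing with $\chi(\phi_0+Ct+\kappa\la x\ra+c)$ would bound $C$ in terms of $\phi_0$ and $\chi$ only. So $f\le\phi_0+Ct$ for large $C$. Arguing likewise for $g$, we find a modulus $\omega$ with
\begin{equation}\label{init}
f(x',t')-g(x,t)\le M+\omega(|x-x'|+t+t').
\end{equation}

Suppose the theorem is false. For small $\eta$ and $\kappa$, the function
\[
f(x',t')-g(x,t)-\frac{|x-x'|^2+(t-t')^2}{2\delta}-\eta t-\kappa\la x\ra
\]
has a maximum $c>M+\eta$, at some $(\bar x',\bar t',\bar x,\bar t)$. By \eqref{init} we can fix $\delta$, independent of $\kappa$, so that $\bar t,\bar t'>0$. Let $(\bar z,\bar s)$ be the midpoint of $(\bar x,\bar t)$ and $(\bar x',\bar t')$, and put
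\[
\tilde f(x)=\sup_t\Big[f(x,t)-\frac{(t-\bar s)^2}{\delta}\Big],\qquad
\tilde g(x)=\inf_t\Big[g(x,t)+\frac{(t-\bar s)^2}{\delta}+\eta t\Big]+\kappa\la x\ra+c .
\]
Write $u^\delta$ and $u_\delta$ for the sup- and inf-convolutions with kernel $|x|^2/2\delta$. Then $\tilde f^\delta\le\tilde g$. By \cite{LL}, $\phi=(\tilde f^\delta)_{\delta/2}$ is bounded in $C^{1,1}$ independently of $\kappa$. Moreover $\tilde f^{\delta/2}\le\phi\le\tilde g_{\delta/2}$, with equality at $\bar z$.

Let $\varphi=\phi(\bar z+\cdot)-\phi(\bar z)$, $a'=f(\bar x',\bar t')$ and $a=g(\bar x,\bar t)$, so that $a'>a$. The last inequalities give
\begin{align*}
f(\bar x'+u,t)&\le a'+\varphi(u)+\tfrac1\delta[(t-\bar s)^2-(\bar t'-\bar s)^2],\\
g(\bar x+u,t)&\ge a+\varphi(u)-\kappa(\la\bar x+u\ra-\la\bar x\ra)-\tfrac1\delta[(t-\bar s)^2-(\bar t-\bar s)^2]-\eta(t-\bar t).
\end{align*}
Subtract the two viscosity inequalities and let $\kappa\to0$ along a subsequence. For the limits of $\varphi,a,a'$, Lemma \ref{J}(ii) gives
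\[\eta\le J(\chi(a'+\varphi),0)-J(\chi(a+\varphi),0).\]
But $\chi(a'+\varphi)\le\chi(a+\varphi)+a'-a$, with equality at $0$. This contradicts Lemma \ref{J}(i).
\end{proof}

For a constant $b$ we have $J(b)\to+\infty$ as $b\to0$, so small constants are subsolutions. In the two phase case, constants near $L$ are supersolutions. In the one phase case, $b+Ct$ is a supersolution for large $C$. With these, the barriers $\phi_0\pm Ct$, and Lemma \ref{J}, Perron's method \cite{Is} gives a continuous solution for all time, as in \cite[Section 8.2]{CGS}. Theorem \ref{comp} gives uniqueness. Applied to translates in $x$ and $t$, it shows that moduli of continuity are preserved and that $f$ is uniformly continuous in time.

\section{The free boundary operator on Lipschitz graphs}

From now on (c) holds, and $f$ is a solution with Lipschitz constant at most $K$ in $x$, where $K\ge1$. Let $U(\cdot,t)=U_{f(\cdot,t)}$, and let $r_0\le1$ be a positive lower bound for $f$ and $L-f$. Constants are \emph{universal} if they depend only on $d$, $K$ and the constants in (a)--(c). All radii are tacitly at most a small universal multiple of $r_0$. By Lemma \ref{J}(i),
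\begin{equation}\label{mono}
U(x+h,y+k,t)\le U(x,y,t)\qquad\text{if }k\ge K|h|.
\end{equation}
For $|q|,|q'|\le K+1$ we have $H(0,0,q)=0$, $\partial_aH\sim1$, $-\partial_bH\sim1$, and
\[|H(a,b,q)-H(a,b,q')|\le C(a+b)|q-q'|.\]
In the one phase case, statements about the absent phase are to be ignored.

These properties are preserved by the rescaling $U(rX,rt)/r$. It replaces $r_0$ by $r_0/r$, and the Lipschitz constant of $F_i$ in the gradient is always at most $\Lambda/r_0$. They are also preserved by the \emph{reflection} $(y,U,f)\mapsto(-y,-U,-f)$, which exchanges the phases.

The \emph{depth} of $X$ is $|y-f(x,t)|$. We put
\begin{gather*}
m^\pm(x,r,t)=|U(x,f(x,t)\mp r,t)|,\qquad
\beta_q(x,r,t)=\frac1r\osc_{z\in B_r(x)}\big(f(z,t)-q\cdot z\big),\\
\B_r(x,t)=\{(x',y):|x'-x|<r,\ |y-f(x',t)|<r\}.
\end{gather*}
The \emph{length} of a time interval $I$ at $(x,r)$ is
\[|I|_{x,r}=\frac1{r^2}\int_Im(x,r,t)\,dt.\]
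We write $I_r^\tau(x,t)$ for the interval that ends at $t$ and has length $\tau$ at $(x,r)$, when it exists, and $I_r=I_r^1$. Time enters our estimates only through the measures $m^\pm dt$, so we may reparametrize it.

\begin{lemma}\label{ell}
At each fixed time the following statements and their reflections hold.
\begin{enumerate}[(i)]
\item $m^\pm(x',r')\le C_Nm^\pm(x,r)$ if $|x'-x|,r'\le Nr$. Also $m^\pm(x,\theta r)\le C\theta^\alpha m^\pm(x,r)$ for $\theta\le1$.
\item $-\partial_yU\sim|\nabla U|\sim m^\pm(x,r)/r$ at the point $(x,f(x)\mp r)$.
\item If $\beta_q(x,r)\le\ep$, then $m^\pm(x',\theta r)\sim\theta m^\pm(x,r)$ for $x'\in B_{r/2}(x)$ and $\ep\le\theta\le1$. If $r^\alpha[\nabla f]_{C^\alpha(B_r(x))}\le1$, this holds for all $\theta\le1$.
\item Let $P\in C^2$ touch $f$ from above at $x_0$, and let $X_0=(x_0,f(x_0))$. Then $p^\pm(x_0)$ exist, and
\[
p^+(x_0)=\limsup_{X\to X_0,\ y<P}\frac{U^+}{P-y}<\infty,\qquad
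p^-(x_0)=\liminf_{X\to X_0,\ y>P}\frac{U^-}{y-P}\le\infty.
\]
If $f\le P$ and $|D^2P|\le2/r$ in $B_{r/4}(x_0)$, or if $r^\alpha[\nabla f]_{C^\alpha(B_r(x_0))}\le1$, then $p^+\le Cm^+(x_0,r)/r$ and $p^-\ge cm^-(x_0,r)/r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{mono}, Harnack chains and the boundary H\"older estimate. In (ii) the upper bound is the interior gradient estimate. By (i), $m^\pm(x,\theta r)\le\frac12m^\pm(x,r)$ for a universal $\theta$. So $-\partial_yU\ge m^\pm/2r$ somewhere between depths $\theta r$ and $r$, and the Harnack inequality for $-\partial_yU\ge0$ gives the lower bound. Part (iii) and the bounds in (iv) are the Lipschitz and Hopf estimates. In the flat case they are applied to the two planes that enclose the graph.

The existence of the limits follows as in \cite[Lemma 11.17]{CS}. Let $a$ be the upper limit. After rescaling $B_r(X_0)$ to unit size, $(a+o(1))(P-y)-U^+$ is a nonnegative supersolution below $P$, with right side $O(r)$. If it were not $o(1)$ at the point $-e_y$, the H\"older estimate and Hopf's lemma would give a smaller value for $a$. The proof for $p^-$ is the same.
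\end{proof}

Iterating (iii) with a fixed small $\theta$ gives a universal $c$ such that
\begin{equation}\label{32}
\beta_q(x,r,t)\le c\ \text{ for all }r\le r_1\quad\Longrightarrow\quad m(x,r,t)\ge c\,(r/r_1)^{3/2}m(x,r_1,t).
\end{equation}

The next lemma allows local test functions, and evaluates the operator on $f$ itself.

\begin{lemma}\label{visc}
Let $(x_k,t_k)\to(x_0,t_0)$ with $t_0>0$. Let $\phi_k$ be $C^2$ in $x$ and $C^1$ in $t$, and touch $f$ from above at $(x_k,t_k)$ in $B_r(x_0)\times(t_k-\tau_k,t_k]$. Suppose $\phi_k(\cdot,t_k)\to P$ in $C^2(B_r(x_0))$. Then
\[\limsup_k\partial_t\phi_k(x_k,t_k)\le H\big(p^+(x_0,t_0),p^-(x_0,t_0),\nabla P(x_0)\big),\]
where the right side is $-\infty$ if $p^-=\infty$. The reflected statement also holds.
\end{lemma}

\begin{proof}
Take $a>p^+$ and $0<b<p^-$, and let $s=P(x)+|x-x_0|^2-y$. Choose $A$ large and then $\rho$ small. In $B_\rho(X_0)$, the function $as-As^2$ is a strict supersolution for the positive phase where $s\ge0$. Likewise $b|s|+As^2$ is a strict subsolution for the equation of $U^-$ where $s\le0$. By Lemma \ref{ell}(iv), on $\partial B_\rho(X_0)$ we have
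\begin{equation}\label{strict}
U^+<as-As^2\ \text{ where }y\le f,\qquad U^->b|s|+As^2\ \text{ where }s\le0 .
\end{equation}
Let $\chi_k$ be a standard cutoff between $B_{1/k}(x_k)$ and $B_{2/k}(x_k)$. Let $g_k$ be smooth and $K$-Lipschitz, with $k^{-3}\le g_k-f(\cdot,t_k)\le k^{-2}$. Then
\[\tilde\phi_k=\chi_k(\phi_k+|x-x_k|^2)+(1-\chi_k)g_k\]
is a test function for $f$ at $(x_k,t_k)$. At time $t_k$ it is uniformly Lipschitz, lies below $\phi_k+|x-x_k|^2$, and converges uniformly to $f(\cdot,t_0)$. By \eqref{Ucont}, for large $k$ the inequalities \eqref{strict} hold for $U_{\tilde\phi_k}$, with $s$ replaced by $\phi_k+|x-x_k|^2-y$. Comparison in $B_\rho(X_0)$ gives $p^+_{\tilde\phi_k}(x_k)\le a$ and $p^-_{\tilde\phi_k}(x_k)\ge b$. Hence $\partial_t\phi_k\le H(a,b,\nabla\phi_k)$ at $(x_k,t_k)$.
\end{proof}

\begin{lemma}\label{two}
Let $\Psi$ and $\psi$ be $C^2$ in space, with $\psi$ of class $C^1$ in time. Suppose that $f(x',t)-f(x,t)-\Psi(x'-x)+\psi(x,t)$ has a local maximum relative to $t\le t_*$ at $(x_*,x_*',t_*)$, where $t_*>0$. Let $q'=\nabla\Psi(x'_*-x_*)$. Then the values $p^\pm$ at $x_*$ and $p'^\pm$ at $x_*'$ are finite, and at the contact point
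\[\partial_t\psi\ge H(p^+,p^-,q'+\nabla\psi)-H(p'^+,p'^-,q').\]
\end{lemma}

\begin{proof}
Subtract $|x-x_*|^4+|x'-x_*'|^4+(t-t_*)^2$, and replace $f(x',t)$ by $f(x',t')-k(t-t')^2$. The maximum points with $t,t'\le t_*$ converge to the given one as $k\to\infty$. Apply Lemma \ref{visc} in $(x',t')$ and its reflection in $(x,t)$, and subtract.
\end{proof}

\begin{lemma}\label{speed}
If $f(\cdot,t_1)\le P=b+|x-x_0|^2/2r$, then $f(\cdot,t)\le P+Cr|[t_1,t]|_{x_0,r}$ for $t\ge t_1$, and the reflected statement holds. In the one phase case, $f(\cdot,t_1)\ge P=b-|x-x_0|^2/2r$ implies $f(\cdot,t)\ge P+cr|[t_1,t]|_{x_0,r}$.
\end{lemma}

\begin{proof}
Otherwise the upper barrier, raised by $\kappa(1+t-t_1)$, touches $f$ at a first time. At the contact point $|\nabla P|\le K$, so $|x-x_0|\le Kr$. By Lemma \ref{ell}, $H\le Cp^+\le Cm(x_0,r,t)/r$ there, which contradicts Lemma \ref{visc}. For the last statement use $H\ge cp^+\ge cm(x_0,r,t)/r$.
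\end{proof}

Let $\tau=|[t',t]|_{x,r}$. Using paraboloids of radius $r\min(1,\sqrt\tau)$ in Lemma \ref{speed}, we obtain
\begin{equation}\label{time}
|f(x,t)-f(x,t')|\le Cr(\sqrt\tau+\tau).
\end{equation}

\section{A Harnack inequality for the level sets}\label{sec:har}

By \eqref{mono}, the level sets of $U$ are $K$-Lipschitz graphs. Define the increment $S_h(X,t)$ of the level set through $X$ by
\[U(x+h,y+S_h,t)=U(x,y,t),\]
with $S_h=f(x+h,t)-f(x,t)$ on the free boundary. It is continuous, and $K$-Lipschitz in $h$. Given a paraboloid $\Psi(h)=b+|h-h_0|^2/2\delta$, with \emph{radius} $\delta$ and \emph{vertex} $h_0$, define the \emph{gap}
\[E(X,t)=\min_h\big[\Psi(h)-S_h(X,t)\big].\]
Minimizers satisfy $|\nabla\Psi(h)|\le K$. The next lemma says that the gap is a supersolution of a uniformly elliptic equation, however small $\nabla U$ may be.

\begin{lemma}\label{bulk}
There are universal $c_0,C_0$ with the following property. If $\varphi\in C^2$ touches $E(\cdot,t)$ from below at a point $X_0$ inside a phase, and $|\nabla\varphi(X_0)|\le c_0$, then at $X_0$
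\[\M^-(D^2\varphi)\le C_0|\nabla\varphi|\Big(\frac1{r_0}+\frac{|\nabla\varphi|}\delta\Big).\]
\end{lemma}

\begin{proof}
We may assume $\M^-(D^2\varphi)>0$ near $X_0$. Let $h_*$ be a minimizer at $X_0$, and let $X_0'=X_0+(h_*,S_{h_*}(X_0))$. Put
\[g(X,X')=y'-y-\Psi(x'-x)+\varphi(X).\]
Near $(X_0,X_0')$, the inequality $g\ge0$ implies $U(X')\le U(X)$, and both are equalities at that point. So the local maximum points of
\[U(X')-U(X)-\tfrac k2g^2-|X-X_0|^4-|X'-X_0'|^4\]
converge to $(X_0,X_0')$ as $k\to\infty$. At such a point let $\mu=-kg$ and $\omega=(-\nabla\Psi(x'-x),1)$. Then
\[P':=\nabla U(X')=-\mu\omega+o(1),\qquad P:=\nabla U(X)=P'+\mu\nabla\varphi+o(1).\]
In particular $\mu\to-\partial_yU(X_0')>0$.

Let $F$ be the operator of the phase. The theorem on sums \cite[Theorem 3.2]{CIL} gives symmetric matrices $A,A'$ with $F(A',P')\ge0\ge F(A,P)$, and a matrix inequality. We apply that inequality to the pairs
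\[(\xi,\xi'),\qquad\xi'=\xi+\eta-(\nabla\varphi\cdot\xi)e_y,\quad\eta\perp\omega,\quad|\eta|\le|\xi|,\]
which are tangent to the level set of $g$. The result is
\[A'\xi'\cdot\xi'+\mu D^2\varphi\,\xi\cdot\xi-\frac\mu\delta|\eta|^2\le A\xi\cdot\xi+o(1)|\xi|^2.\]
Let $\Pi$ be the orthogonal projection onto $\omega^\perp$, and take $\eta=\theta\Pi A'\xi/\|A'\|$ with $0\le\theta\le1$. Then
\begin{equation}\label{mat}
A-A'\ge\mu D^2\varphi+2\theta\frac{A'\Pi A'}{\|A'\|}-\Big[C(\theta^2+|\nabla\varphi|)\|A'\|+\frac{\mu\theta^2}\delta+o(1)\Big]\mathrm{Id}.
\end{equation}
By ellipticity, $\M^-(A-A')\le\Lambda|P-P'|/r_0$. Hence
\begin{equation}\label{mat2}
\mu\M^-(D^2\varphi)+2\lambda\theta\frac{\|\Pi A'\|^2}{\|A'\|}\le C(\theta^2+|\nabla\varphi|)\|A'\|+C\mu\Big(\frac{\theta^2}\delta+\frac{|\nabla\varphi|}{r_0}\Big)+o(1).
\end{equation}

It remains to control $\|A'\|$. We have $\M^+(A')\ge-C\mu/r_0$. By \eqref{mat} with $\theta=0$, we also have
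\[\M^-(A')\le\M^-(A)+\M^+(A'-A)\le C\mu/r_0+C|\nabla\varphi|\|A'\|.\]
Up to an error of norm $2\|\Pi A'\|$, the matrix $A'$ is a multiple of $\omega\otimes\omega$. So for small $c_0$ these two inequalities give $\|A'\|\le C_1(\|\Pi A'\|+\mu/r_0)$.

If $\|A'\|\le2C_1\mu/r_0$, take $\theta=0$ in \eqref{mat2}. Otherwise $\|\Pi A'\|\ge\|A'\|/2C_1$, and we take $\theta=C_2|\nabla\varphi|$. For $C_2$ large and $c_0$ small, the second term on the left then absorbs the first term on the right. In both cases, divide by $\mu$ and let $k\to\infty$.
\end{proof}

Thus, in a bounded open subset of a phase, $E$ obeys the comparison principle with functions $\varphi$ that satisfy, for some $r\le r_0$,
\begin{equation}\label{cmp}
|\nabla\varphi|\le\min(c_0,\delta/r),\qquad\mathcal L_r\varphi:=\M^-(D^2\varphi)-2C_0|\nabla\varphi|/r>0 .
\end{equation}
In the next two lemmas time is fixed.

\begin{lemma}\label{trans}
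(i) Let $0\le\gamma\le\min(\delta,r)$. If $E\ge0$ in $\B_r(x)$ and $E\ge\gamma$ on the graph over $B_r(x)$, then $E\ge c\gamma$ in $\B_{\theta r}(x)$. Here $c,\theta$ are universal.

(ii) For each $\eta\in(0,1)$ there is $N$ with the following property. Let $\Xi$ be $5K$-Lipschitz with $\Xi(0)=0$. If $f(z+h)-f(z)\le\Xi(h)+r/N$ whenever $z,z+h\in B_{Nr}(x)$, then $S_h\le\Xi(h)+\eta r$ in $\B_r(x)$ for $|h|\le r$.
\end{lemma}

\begin{proof}
(i) Let $\rho=r/4K$. Given a phase, let $Y$ be the point of depth $\rho/2$ over $x$ on the other side of the graph. For $A$ large and then $c$ small, the function $c\gamma(e^{-A|X-Y|^2/\rho^2}-e^{-A})$ satisfies \eqref{cmp} in the part of the phase inside $B_\rho(Y)$. It lies below $E$ on the boundary of that set, and hence inside.

(ii) Take $r=1$ and $|h_1|\le1$. Let $\delta=\eta/50K^2$ and
\[\Psi(h)=\Xi(h_1)+\frac1N+\frac\eta4+\frac{|h-h_1|^2}{2\delta},\]
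so that $\Psi\ge\Xi+1/N$. Then $E\ge-C$ everywhere, and $E\ge0$ on the graph over $B_{N-2}(x)$. Let $\mu(\rho)=\sup_{\B_\rho(x)}E^-$. Part (i), applied to $E+\mu(\rho)$, gives
\[\mu(\theta\rho)\le\mu(\rho)-c\min(\mu(\rho),\delta)\qquad\text{for }1\le\rho\le N-2.\]
So $\mu(1)\le\eta/2$ if $N$ is large, and then $S_{h_1}\le\Psi(h_1)+\eta/2\le\Xi(h_1)+\eta$ in $\B_1(x)$.
\end{proof}

\begin{lemma}\label{inter}
(i) Let $|h|+|k|\le c\sigma r$ and $S_h\le k$ in $\B_{2r}(x)$. Then the values of $k-S_h$ at any two points of $\B_r(x)$ that lie in the same phase and have depth at least $\sigma r$ are comparable. The constant depends on $\sigma$.

(ii) Let $X$ have depth $r$, and let $|q|\le2K$. If $|S_h-q\cdot h|\le\ep$ in $B_{r/4K}(X)$ for $|h|\le r$, then $|\nabla_hS_h(X)-q|\le C\ep/r$ for $|h|\le cr$.
\end{lemma}

\begin{proof}
Take $r=1$. In (i), apply the Harnack inequality to $U(X)-U(X+(h,k))\ge0$. By Lemma \ref{ell}(ii) this function is comparable to $m^\pm(x,1)(k-S_h)$.

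In (ii) we may assume that $\ep$ is small. Let $|e|=1$, $\xi=(e,q\cdot e)$ and $v=\partial_\xi U$. In a ball $B=B_c(X)$ we have $|U(Z+s\xi)-U(Z)|\le C\ep m^\pm$ for $|s|\le c$. By the H\"older estimate for $v$, whenever $B_\rho(Z)\subset B$ and $\theta$ is small,
\[|v(Z)|\le\frac{C\ep m^\pm}{\theta\rho}+C\theta^\alpha\sup_{B_\rho(Z)}|v|.\]
Take $\rho=\frac12\operatorname{dist}(Z,\partial B)$, multiply by $\rho$, take the supremum over $Z$, and fix $\theta$ small. This gives $|v|\le C\ep m^\pm$ in $B_{c/2}(X)$. The claim follows, since $\nabla_hS_h(X)$ is the value of $-\nabla_xU/\partial_yU$ at $X+(h,S_h)$.
\end{proof}

We now carry a gap from the interior of the phases to the free boundary. The result is stated at unit scale.

\begin{proposition}\label{harnack}
There are universal $c,C,\sigma,\tau>0$, with $C\tau\le1/2$, for which the following holds. Let $a^\pm(t)=m^\pm(0,1,t)$, and let $I=[t_1,t_2]$ have $|I|_{0,1}\le\tau$. Assume that one of these conditions holds throughout $I$:
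\begin{enumerate}[(A)]
\item $\delta=1$, $|h_0|\le4K$, and $\beta_q(0,1,t)\le c$ for some $q$;
\item $|h_0|+K\delta\le1$ and $[\nabla f(\cdot,t)]_{C^\alpha(B_3)}\le1$. In this case the constants also depend on $\alpha$.
\end{enumerate}
Let $\mu_0$ and the continuous functions $\gamma^\pm(t)$ take values in $[0,c\delta]$. For $t\in I$, suppose that $E\ge0$ in $\B_1(0,t)$, and that $E\ge\gamma^\pm(t)$ at the points of $\B_1(0,t)\cap D^\pm$ of depth at least $\sigma$. Suppose also that $E(\cdot,t_1)\ge\mu_0$ on the graph over $B_1$. Then, on the graph over $B_{1/2}$,
\[E(\cdot,t_2)\ge\big(1-C|I|_{0,1}\big)\Big(\mu_0+c\int_I(a^+\gamma^++a^-\gamma^-)\,dt\Big).\]
\end{proposition}

\begin{proof}
\emph{Step 1} (a barrier in time). Let $a=a^++a^-$. Let $\zeta$ be a cutoff supported in $B_{3/4}$ and equal to $1$ on $B_{1/2}$. Put
\[
\mu(t)=\mu_0+c_1\int_{t_1}^t(a^+\gamma^++a^-\gamma^-),\qquad
\psi=\mu(t)\zeta(x)-C_1\int_{t_1}^ta\mu-\kappa(1+t-t_1).
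\]
It suffices to show, for each $\kappa>0$, that $E>\psi$ on the graph over $B_1$. Otherwise there is a first contact, at some $X_*=(x_*,f(x_*,t_*))$ with $t_*>t_1$. Since $E\ge0$, we have $|x_*|<3/4$ and $\mu(t_*)>0$. Freeze $t=t_*$. Let $h_*$ be a minimizer at $X_*$, and put $x_*'=x_*+h_*$ and $q'=\nabla\Psi(h_*)$. Let $E_*\ge E$ be the gap for $\Psi_*=\Psi+|h-h_*|^2/2\delta$. It also equals $\psi$ at $X_*$.

\emph{Step 2} (the slope of the gap). We claim that, as $s\downarrow0$,
\begin{equation}\label{slope}
E_*(X_*\mp se_y)\ge\psi(x_*)+\theta^\pm s-o(s),\qquad\theta^\pm=c_2\gamma^\pm-C_2\mu .
\end{equation}
Write $u=x-x_*$, $Z=X-X_*$ and $\ell(X)=f(x_*)+(q'+\nabla\psi(x_*))\cdot u-y$. In case (A) take $\alpha=1/2$. For a universal $C_3$ and $|Z|\le1/4$, we have
\begin{align}
&f(x)-y\ge\ell-C_3|Z|^{1+\alpha},\label{al}\\
&E_*(X)-\psi(x)\ge|\ell|-C_3|Z|^{1+\alpha}\qquad\text{if }y\le f(x)\text{ and }\ell\le-C_3|Z|^{1+\alpha}.\label{be}
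\end{align}
In case (B), \eqref{al} is Taylor's formula, and \eqref{be} concerns only the point $X_*$. In case (A), \eqref{al} follows from $f(x)\ge f(x_*')-\Psi(x_*'-x)+\psi(x)$. To get \eqref{be}, start from $f(x')\le f(x_*)+\Psi(x'-x_*)-\psi(x_*)$. Maximizing a quadratic in $x'$ gives
\[\sup_h\big[f(x+h)-\Psi_*(h)\big]\le f(x_*)-\psi(x_*)+q'\cdot u+|u|^2.\]
Now \eqref{be} follows, because $S_h(X)\le f(x+h)-y$ when $y\le f(x)$.

Fix a phase, put $s=\pm\ell$ accordingly, and define
\[b_1=s-A|Z|^{1+\alpha}+B|s|^{1+\alpha},\qquad b_2=-s-A|Z|^{1+\alpha}+B|s|^{1+\alpha},\qquad A=2C_3+2.\]
Choose $B$ large and then $\rho$ small. Since $|s|\le C|Z|$, we have $\mathcal L_1b_i\ge1$ and $B|s|^\alpha\le1$ in $B_\rho(X_*)$. In the set
\[W=B_\rho(X_*)\cap D^\pm\cap\{s>-C_3|Z|^{1+\alpha}\}\]
it follows that
\[b_1\le2\big(s^+-(C_3+1)|Z|^{1+\alpha}\big),\qquad b_2\le-2|Z|^{1+\alpha}.\]
We compare $E_*$ with $\psi+w$ in $W$, where $w=c_2\gamma^\pm b_1+C_2\mu b_2$.

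On $\partial W\cap B_\rho(X_*)$, the inequalities \eqref{al}, \eqref{be} and $E_*\ge\psi$ on the graph give
\[E_*-\psi\ge(|\ell|-C_3|Z|^{1+\alpha})^+\ge w.\]
On $\partial W\cap\partial B_\rho(X_*)$, the points where $b_1>0$ have depth at least $\sigma:=\rho^{1+\alpha}/2$. In case (B) this is Taylor's formula. In case (A) it holds for small $c$, because flatness and \eqref{al} give $|f-y-\ell|\le C\sqrt c$. Since $\psi\le\mu$, we get $E_*-\psi\ge w$ on this part too, for $c_2$ small and $C_2$ large.

Finally, $\mathcal L_1(\psi+w)\ge(C_2-C)\mu>0$, and $|\nabla(\psi+w)|\le Cc\delta$. So \eqref{cmp} holds for small $c$. At points where $s=0$, the term $|s|^{1+\alpha}$ may be replaced by an arbitrarily large multiple of $s^2$, so they cause no trouble. Hence $E_*\ge\psi+w$ in $W$, which gives \eqref{slope}.

\emph{Step 3} (the contradiction). Let $p^\pm$ and $p'^\pm$ be as in Lemma \ref{two}, and let $X_*'=(x_*',f(x_*'))$. Taking $h=h_*$ in \eqref{slope}, we find
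\[U\big(X_*'-(1+\theta^+-o(1))se_y\big)\le U(X_*-se_y),\qquad U\big(X_*'+(1-\theta^-+o(1))se_y\big)\le U(X_*+se_y).\]
That is, $p^+\ge(1+\theta^+)p'^+$ and $p^-\le(1-\theta^-)p'^-$. By Lemma \ref{ell}(iv),
\[p^+\ge ca^+,\qquad p'^+\le Ca^+,\qquad p^-\le Ca^-,\qquad p'^-\ge ca^-.\]
Whatever the signs of $\theta^\pm$, it follows that
\[p^+-p'^+\ge a^+(c\gamma^+-C\mu),\qquad p'^--p^-\ge a^-(c\gamma^--C\mu).\]
Replacing $q'$ by $q'+\nabla\psi$ changes $H(p'^+,p^-,\cdot)$ by at most $Ca\mu$. So Lemma \ref{two} gives
\[\partial_t\psi\ge c_4(a^+\gamma^++a^-\gamma^-)-C_4a\mu,\]
where $c_4,C_4$ do not depend on $c_1,C_1$. With $c_1\le c_4$ and $C_1\ge C_4$, this contradicts the definition of $\psi$.
\end{proof}

\section{Flat free boundaries}\label{sec:flat}

\begin{theorem}\label{epsreg}
There is a universal $\alpha>0$, and for each $\tau\in(0,1]$ there are $\ep_\tau,C_\tau>0$, with the following property. If $\beta_q(x_0,r,t)\le\ep_\tau$ for all $t\in I_r^\tau(x_0,t_0)$, then
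\[r^\alpha[\nabla f(\cdot,t)]_{C^\alpha(B_{r/2}(x_0))}\le C_\tau\qquad\text{for all }t\in I_r^{\tau/2}(x_0,t_0).\]
\end{theorem}

We say that $(x_0,t_0)$ is \emph{$(q,\ep)$-flat at scale $r$} if $I_r(x_0,t_0)$ exists and $|S_h-q\cdot h|\le\ep r$ in $\B_r(x_0,t)$, for all $|h|\le r$ and $t\in I_r(x_0,t_0)$.

\begin{lemma}\label{improve}
There are universal $\vartheta,\ep_0$ such that a point that is $(q,\ep)$-flat at scale $r$, with $\ep\le\ep_0$, is $(q',\ep/2)$-flat at scale $\vartheta r$ for some $q'$.
\end{lemma}

\begin{proof}
Take $r=1$ and $x_0=0$. Reparametrize time so that $t_0=0$ and $m(0,1,t)=1$. Note that $|q|\le K+1$. By Lemma \ref{ell}(iii), $m(x,\rho,t)\sim\rho$ for $|x|<1/2$, $\ep\le\rho\le1$ and $-1\le t\le0$. Let $\iota=3\sqrt\ep$, and define
\[\CC_\rho(x,t)=\{(X,t'):t-\rho\le t'\le t,\ X\in\B_\rho(x,t')\},\qquad\CC_\rho=\CC_\rho(0,0).\]
Fix $\bar h$ and a cylinder $\CC_\rho(x,t)\subset\CC_{1/2}$. Let $O(\rho,s)\le2\ep$ be the oscillation of $S_h(X,t')-q\cdot h$ over $(X,t')\in\CC_\rho(x,t)$ and $|h-\bar h|\le s$.

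\emph{Step 1} (decay of oscillation). We claim that, for universal $c,\theta,\rho_0$,
\begin{equation}\label{dec}
O(\theta\rho,s-\iota)\le(1-c)O(\rho,s)+C\ep s/\rho\qquad\text{if }\rho\le\rho_0,\ \ s\ge\iota,\ \ |\bar h|+s\le c\rho .
\end{equation}
Let $O=O(\rho,s)$, let $M$ be the corresponding supremum, and let $\rho'=\rho/4$. Put
\[u^\pm(t')=M+q\cdot\bar h-S_{\bar h}\big((x,f(x,t')\mp\rho'/2),t'\big)\in[0,O].\]
Choose a universal $\tau'$ so that $[t-2\tau'\rho,t]$ has length at most $\tau$ at $(x,\rho')$. Consider the mean of $u^\pm$ over both phases and over $t'\in[t-2\tau'\rho,t-\tau'\rho]$, with weights $m^\pm(x,\rho',t')$. The reflection replaces $u^\pm$ by $O-u^\mp$, so we may assume that this mean is at least $O/2$.

For $|h_1-\bar h|\le s-\iota$, let $\Psi(h)=M+q\cdot h+|h-h_1|^2/2\rho'$. Minimizers have $|h|\le1$ if $\rho_0$ is small. If $|h|\le1$ and $|h-h_1|\ge\iota$, then $\Psi(h)-S_h\ge2\ep\ge O$. Hence $E\ge0$ in $\CC_\rho(x,t)$. At points of $\B_{\rho'}(x,t')\cap D^\pm$ of depth at least $\sigma\rho'$, we use Lemma \ref{inter}(i) for the increment $\bar h$, and Lemma \ref{inter}(ii) to vary $h$. This gives
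\[E\ge\gamma^\pm(t'):=\big(cu^\pm(t')-C\ep s/\rho\big)^+.\]
Apply Proposition \ref{harnack}(A) at scale $\rho'$, with initial time $t-2\tau'\rho$ and any final time in $[t-\tau'\rho,t]$. Then apply Lemma \ref{trans}(i). We obtain $E\ge cO-C\ep s/\rho$ in $\CC_{\theta\rho}(x,t)$. So $S_{h_1}-q\cdot h_1\le M-cO+C\ep s/\rho$ there, which proves \eqref{dec}.

By iteration, if $s\ge j\iota$ and $|\bar h|+s\le c\theta^j\rho$, then
\begin{equation}\label{decj}
O(\theta^j\rho,s-j\iota)\le(1-c)^jO(\rho,s)+C\theta^{-j}\ep s/\rho .
\end{equation}

\emph{Step 2} (a Lipschitz estimate above scale $\iota$). Fix $j$ with $(1-c)^j\le1/8$, and let
\[N(R)=\sup\Big\{\frac{|S_h(X,t)-q\cdot h|}{|h|+j\iota}:\ |h|\le1,\ (X,t)\in\CC_R\Big\}<\infty.\]
Let $1/4\le R'<R\le1/2$ and $\rho=\rho_0(R-R')$. Take $(X,t)\in\CC_{R'}$ and put $s=|h|+j\iota$. If $s\ge c\theta^j\rho$, the quotient is at most $C\ep/\rho$. If $s<c\theta^j\rho$ and $X$ has depth at least $\theta^j\rho$, the same bound follows from Lemma \ref{inter}(ii). In the remaining case use \eqref{decj} in $\CC_\rho(x,t)$ with $\bar h=0$. Since $S_0=0$ and $O(\rho,s)\le4sN(R)$, we conclude in all cases that
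\[N(R')\le\tfrac12N(R)+\frac{C\ep}{R-R'}.\]
The usual iteration lemma \cite[Lemma V.3.1]{Gi} gives $N(1/4)\le C\ep$.

\emph{Step 3} (improvement). Let $|\bar h|\le\vartheta$ and $s=\vartheta^3$, and center the cylinders at $(0,0)$. We may assume $\rho_0\le1/4$. By Step 2, $O(\rho_0,s)\le C\ep\vartheta$ if $\iota\le\vartheta$. Fix a large universal $C_5$, so that $I_\vartheta(0,0)\subset[-C_5\vartheta,0]$. Apply \eqref{decj} with the largest $j$ such that $\theta^j\rho_0\ge C_5\vartheta$. This is allowed if $\ep_0$ is small in terms of $\vartheta$. For a universal $\alpha'>0$ we get
\[\osc_{\CC_{C_5\vartheta}}S_{\bar h}\le C\ep\vartheta^{1+\alpha'}\qquad\text{for all }|\bar h|\le\vartheta .\]
In particular, the second differences of $f(\cdot,0)$ in $B_\vartheta$ obey this bound. By Whitney's inequality \cite{Br}, a continuous function on a ball differs from some affine function by at most $C(d)$ times its largest second difference. So there is $q'$ with $|S_h-q'\cdot h|\le C\ep\vartheta^{1+\alpha'}$ in $\CC_{C_5\vartheta}$ for $|h|\le\vartheta$. Choose $\vartheta$ with $C\vartheta^{\alpha'}\le1/2$.
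\end{proof}

\begin{proof}[Proof of Theorem \ref{epsreg}]
Take $r=1$ and $x_0=0$. Let $N$ be given by Lemma \ref{trans}(ii) with $\eta=\ep_0$. Put $\rho=c\tau/N$ and $\ep_\tau=\rho/N$. Let $|x|<1/2$ and $t\in I_1^{\tau/2}(0,t_0)$. By Lemma \ref{ell}(iii), $I_\rho(x,t)\subset I_1^\tau(0,t_0)$. By Lemma \ref{trans}(ii) and its reflection, $(x,t)$ is $(q,\ep_0)$-flat at scale $\rho$. Iterating Lemma \ref{improve}, we find that $f(\cdot,t)$ is within $2^{-j}\ep_0\vartheta^j\rho$ of an affine function on $B_{\vartheta^j\rho}(x)$, for every $j$. This is the stated estimate, with $\vartheta^\alpha=1/2$.
\end{proof}

\section{Ancient flows are planar}\label{sec:anc}

\begin{theorem}\label{liou}
For each $\bar\ep>0$ there is $T\ge1$, depending only on $\bar\ep$ and universal constants, with the following property. If $r\le r_0/T$ and $|[0,t_0]|_{x_0,r}\ge T$, then there is $q$ such that $\beta_q(x_0,r,t)\le\bar\ep$ for all $t\in I_r(x_0,t_0)$.
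\end{theorem}

Suppose this fails for $T=k$, for all $k$, with solutions $f_k$ and operators that may depend on $k$. Rescale, translate and reparametrize time so that $r=1$, $x_0=0$, $t_0=0$, $f_k(0,0)=0$, and $m_k(0,1,t)=1$ on $[-k,0]$. By \eqref{time}, a subsequence converges locally uniformly to some $f_\infty$ on $\R^d\times(-\infty,0]$. By Lemma \ref{ell}(i),(ii), we may also assume that $m_k(x,r,\cdot)$ converges weakly-$*$ for every $(x,r)$.

For the rest of this section, $m$, lengths and the intervals $I_r^\tau$ refer to these limits. All the intervals $I^\tau_r$ exist. Lemma \ref{ell}(i), Lemma \ref{speed} and \eqref{time} pass to the limit. So does Lemma \ref{ell}(iii), on time intervals where its hypothesis holds. We shall reach a contradiction by showing that $\nabla f_\infty$ is constant.

Call $(x,t)$ \emph{regular at scale $r$} if $r^\alpha[\nabla f_k(\cdot,t')]_{C^\alpha(B_{3r}(x))}\le1$ for all $t'\in I_r(x,t)$ and all large $k$. By Theorem \ref{epsreg} and Lemma \ref{ell}(iii), for each $\tau$ there are $\ep'_\tau,\theta_\tau>0$ such that
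\begin{equation}\label{reg}
\beta_q(x,r,\cdot)\le\ep'_\tau\text{ on }I_r^\tau(x,t)\quad\Longrightarrow\quad(x,t)\text{ is regular at scale }\theta_\tau r,
\end{equation}
and in that case $I_{\theta_\tau r}(x,t)\subset I_r^\tau(x,t)$.

Fix $q$ with $|q|\le K$, and let
\[R=\sup_{t\le0}\operatorname{Lip}\big(f_\infty(\cdot,t)-q\cdot x\big)\le2K.\]
For a unit vector $e$, put $q^*=q+Re$, $g=f_\infty-q^*\cdot x$ and $\beta=\beta_{q^*}$. For every $s>0$,
\begin{equation}\label{ext}
g(x+h,t)-g(x,t)\le R(|h|-e\cdot h)\le\frac Ks|h-se|^2 .
\end{equation}
The constants in the next two lemmas do not depend on $q$ or $e$. The first lemma is a strong maximum principle at regular points.

\begin{lemma}\label{hopf}
There is a universal $\tau_0>0$, and for all $\ep>0$ and $N\ge1$ there is $\eta>0$, with the following property. If $(x,t)$ is regular at scale $r$ and $|\nabla g(x,t)|\le\eta$, then $\beta(x,Nr,\cdot)\le\ep$ on $I_r^{\tau_0}(x,t)$.
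\end{lemma}

\begin{proof}
Take $x=0$ and $r=1$. Let $\tau_0$ be half the constant $\tau$ of Proposition \ref{harnack}(B), and let $I=I_1^{\tau_0}(0,t)$. The parameters below are chosen in the order $l,\sigma',\eta,s,k$. Fix $l\ge2N$ with $4KN^2/l\le\ep/4$. For small $s$ we have $g(se,t)-g(0,t)\ge-2\eta s$. Let
\[\Psi(h)=q^*\cdot h+\frac{2K}s|h-se|^2+\eta s,\]
whose radius is $\delta=s/4K$, and let $S_h$ and $E$ refer to $f_k$. Apply Lemma \ref{trans}(ii) with $\Xi(h)=q\cdot h+R|h|$. For large $k$ and $t'\in I$, we get
\begin{equation}\label{pos}
\Psi(h)-S_h\ge\frac Ks|h-se|^2\qquad\text{in }\B_{4l}(0,t'),\text{ for }|h|\le1 .
\end{equation}
So $E\ge0$ there. At time $t$ we also have $E\le4\eta s$ at the free boundary point over $0$.

Let $\gamma^\pm(t')$ be the smaller of $c\delta$ and the infimum of $E$ over the points of $\B_1(0,t')\cap D^\pm$ of depth at least $\sigma$. Proposition \ref{harnack}(B) gives
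\[\int_I(a^+\gamma^++a^-\gamma^-)\,dt'\le C\eta s.\]
So, for $t'$ outside a set of length $C\sqrt\eta$, there is such a point in one of the phases, and an $h$, with $\Psi(h)-S_h\le\sqrt\eta\,s$. By \eqref{pos}, $|h-se|\le\eta^{1/4}s$.

Fix such a $t'$, and let $z\in B_N$. By Lemma \ref{ell}(i), that phase contains a level set whose depth over $B_{2l}$ lies between $\sigma'$ and $\ep/8$. Here $\sigma'>0$ depends only on $l$ and $\ep$. By Lemma \ref{inter}(i), $S_h\ge q^*\cdot h-C(l,\sigma')\sqrt\eta\,s$ along this level set. Sum this over $\lfloor l/s\rfloor$ steps of size $h$, starting over $z$. For small $\eta$ and $s$, and large $k$, we get
\[g(z+le,t')\ge g(z,t')-\ep/2.\]
By \eqref{ext}, $g(z+le,t')\le g(z',t')+\ep/4$ for every $z'\in B_N$. Hence $\osc_{B_N}g(\cdot,t')\le3\ep/4$. Every other time in $I$ is within length $C\sqrt\eta$ of such a $t'$, so \eqref{time} finishes the proof.
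\end{proof}

The second lemma carries extremal flatness backward in time. It assumes no regularity.

\begin{lemma}\label{back}
For each $\ep>0$ there is $\eta>0$ such that $\beta(x,r,t)\le\eta$ implies $\beta(x,r,\cdot)\le\ep$ on $I_r(x,t)$.
\end{lemma}

\begin{proof}
It suffices to prove this on $I_r^{\tau_1}(x,t)$ for a universal $\tau_1$, since that statement can be iterated finitely many times. Take $x=0$, $r=2$ and $t=0$, and reparametrize time so that $m(0,1,\cdot)=1$. Let $\kappa$ be a small universal constant, fixed below, and let $\eta\le\kappa$.

Let $t'\in[-\kappa,0]$ and $z\in B_1$. By \eqref{ext} with $s=1$,
\[g(z,t')-K|h+e|^2\le g(z+h,t')\le g(z,t')+K|h-e|^2\qquad\text{for all }h.\]
Lemma \ref{speed} then gives
\[g(z+e,0)-C\kappa\le g(z,t')\le g(z-e,0)+C\kappa.\]
Thus $\osc_{B_1}g(\cdot,t')\le C\kappa$. By Lemma \ref{ell}, $m(z,\kappa,t')\sim\kappa$ for $z\in B_{1/2}$, with constants independent of $\kappa$.

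Let $l=\sqrt\kappa$, and let $z_j=2jle$ for $0\le j<1/4l$. By \eqref{ext} with $s=l$,
\[\osc_{B_\kappa(z_j)}g(\cdot,t')\le g(z_j-le,t')-g(z_j+le,t')+2K\kappa^{3/2}.\]
The sum over $j$ telescopes and is at most $C\kappa$. So for some $j$ the mean of $\beta(z_j,\kappa,\cdot)$ over $[-\kappa,0]$ is at most $C\sqrt\kappa$. By \eqref{time}, this function is H\"older continuous with exponent $1/2$ in the variable $t'/\kappa$. Therefore $\beta(z_j,\kappa,\cdot)\le C\kappa^{1/6}$ on $[-\kappa,0]$. This interval has length comparable to $1$ at $(z_j,\kappa)$.

By \eqref{reg} we can now fix $\kappa$ so that $(z_j,0)$ is regular at a universal scale $\rho$. Interpolating with $\osc_{B_2}g(\cdot,0)\le2\eta$ gives $|\nabla g(z_j,0)|\le C\eta^{\alpha/(1+\alpha)}$. Lemma \ref{hopf}, with $N=3/\rho$, gives the claim on $I_\rho^{\tau_0}(z_j,0)$. That interval contains $I_2^{\tau_1}(0,0)$ for a universal $\tau_1$.
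\end{proof}

\begin{proof}[Proof of Theorem \ref{liou}]
Suppose $R>0$, and let $\ep\le\ep_1'$. Let $\eta_2$ be given by Lemma \ref{back} for this $\ep$. Let $\eta_1$ be given by Lemma \ref{hopf}, with $\eta_2$ in place of $\ep$ and $N=2/\theta_1$. Choose $(x_1,t_1)$ so that $f_\infty(\cdot,t_1)$ is differentiable at $x_1$ and $|\nabla f_\infty(x_1,t_1)-q|$ is close to $R$. Let $e$ be the direction of $\nabla f_\infty(x_1,t_1)-q$. In this way we can arrange that $|\nabla g(x_1,t_1)|\le\frac14\min(\eta_1,\eta_2)$.

By differentiability, $\beta(x_1,r,t_1)\le\eta_2$ for small $r$. Suppose this holds for some $r$. By Lemma \ref{back}, $\beta(x_1,r,\cdot)\le\ep$ on $I_r(x_1,t_1)$. By \eqref{reg}, $(x_1,t_1)$ is regular at scale $\theta_1r$. By Lemma \ref{hopf}, $\beta(x_1,2r,t_1)\le\eta_2$. So all of these statements hold for every $r>0$.

By interpolation, $|\nabla g|\le\ep'':=C\ep^{\alpha/(1+\alpha)}$ on $B_{\theta_1r}(x_1)\times I_{\theta_1r}(x_1,t_1)$. On this time interval, Lemma \ref{ell}(iii) gives $m(x_1,\theta_1r,\cdot)\le Cr\,m(x_1,1,\cdot)$ for large $r$. Hence these cylinders exhaust $\R^d\times(-\infty,t_1]$. We have found $q^*$ and $t_1$ with
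\[|q^*-q|=R,\qquad|\nabla f_\infty-q^*|\le\ep''\quad\text{for }t\le t_1.\]
This is trivially true if $R=0$.

Apply this statement first with $q=0$, obtaining $q^*$ with $|q^*|\le K$. Apply it again with $q=q^*$, obtaining $q^{**}$. At early times $\nabla f_\infty$ is within $\ep''$ of both vectors. So the second value of $R$, which is $|q^{**}-q^*|$, is at most $2\ep''$. That is, $|\nabla f_\infty-q^*|\le2\ep''$ for all $t\le0$. Since $\ep$ is arbitrary, $\nabla f_\infty$ is constant. This contradicts the choice of the $f_k$.
\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{crit}}

\subsection{Theorem \ref{main}(i)}
Only the last sentence was left open in Section \ref{sec:comp}. If a smooth test function touches the function $\overline f$ of \eqref{heights} from above, then its graph touches $\{U>0\}$ from outside. So $\overline f$ is a subsolution of \eqref{PE}. Likewise $\underline f$ is a supersolution. Theorem \ref{comp} gives $\overline f\le f\le\underline f$, while $\underline f\le\overline f$ by definition.

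\subsection{Theorem \ref{crit} and Theorem \ref{main}(ii)}
Let $T_*$ be given by Theorem \ref{liou} with $\bar\ep=\ep_1$, let $r_*=r_0/T_*$, and define $\Sigma(t)$ by \eqref{Sigma}. These sets are closed and nonincreasing. The estimate in Theorem \ref{crit} follows from Theorems \ref{liou} and \ref{epsreg}.

If $x_0\notin\Sigma(t_0)$, the inequality in \eqref{Sigma} fails with one and the same $r$ in a neighborhood of $(x_0,t_0)$. In a smaller neighborhood $f(\cdot,t)$ is therefore bounded in $C^{1,\alpha}$. Decreasing $\alpha$ if necessary, so is $U(\cdot,t)$ up to the graph from each side. By \eqref{time} and \eqref{Ucont}, $f$ and $U$ are H\"older continuous in time. By interpolation, $\nabla f$ and $p^\pm$ are H\"older continuous in $(x,t)$. By Lemma \ref{visc}, $f$ is a viscosity solution of $\partial_tf=\Phi(x,t)$, where $\Phi=H(p^+,p^-,\nabla f)$ is H\"older continuous. So $\partial_tf=\Phi$ classically.

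\subsection{Theorem \ref{main}(iii)}
Let $x_0\in\Sigma(t_0)$. By \eqref{time}, $|f(x_0,t)-f_0(x_0)|\le Cr$ for all $t\le t_0$ and $r\le r_*$. So the point has not moved.

Suppose that $f(\cdot,t_1)$ has gradient $q$ at $x_0$, for some $t_1\in[0,t_0)$. If $|[t_1,t_0]|_{x_0,r}\to0$ as $r\to0$, then \eqref{time} gives $\beta_q(x_0,r,\cdot)\to0$ uniformly on $[t_1,t_0]$. By \eqref{32} this contradicts \eqref{Sigma}. So these lengths are bounded below along some sequence $r_k\to0$.

Let $\ep$ be a small universal constant. Apply \eqref{time} at scale $r_k$, and then Lemma \ref{trans}(ii) and its reflection. Rescale a suitable fixed fraction of $r_k$ to $1$. We obtain $\tau_3\in(0,\ep)$, independent of $k$, and an interval $I\subset[t_1,t_0]$ that starts at $t_1$ and has $|I|_{x_0,1}=\tau_3$, such that
\[|S_h-q\cdot h|\le\ep\qquad\text{in }\B_1(x_0,t),\text{ for }|h|\le5K,\ t\in I.\]
For $|h_1|\le1$, let $\Psi(h)=\ep+q\cdot h+|h-h_1|^2/2$. Then $E\ge0$ in $\B_1(x_0,t)$. By differentiability, $E(\cdot,t_1)\ge\ep-o(1)$ on the graph over $B_1(x_0)$ as $k\to\infty$. Proposition \ref{harnack}(A), with $\gamma^\pm=0$, gives for large $k$
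\[f(x+h_1,t)-f(x,t)-q\cdot h_1\le C\ep\tau_3\qquad\text{for }x\in B_{1/2}(x_0),\ t\in I.\]
Hence $\beta_q(x_0,\tau_3,\cdot)\le C\ep$ on $I$. Also, by Lemma \ref{ell}(iii), $|I|_{x_0,\tau_3}\ge c$ with $c$ independent of $\ep$ and $\tau_3$. For small $\ep$, Theorem \ref{epsreg} shows that $f(\cdot,t)$ is bounded in $C^{1,\alpha}$ near $x_0$ on a subinterval of $I$. There $m(x_0,r,t)\ge cr$ for small $r$, which contradicts \eqref{Sigma}.

The remaining assertions follow by taking $t_1=0$ and using Rademacher's theorem.

\subsection{Theorem \ref{main}(iv)}
In the two phase case $f$ stays in a fixed compact subset of $(0,L)$. By the Harnack inequality $m(x,r_*,t)\ge c>0$, so $\Sigma(t)$ is empty for large $t$. In the one phase case $J(b)>0$ for every constant $b$. So the flat solution starting from $\inf f_0$ tends to infinity, and by a fixed time every point has moved.

Now let $\operatorname{Lip}f_0\le K_*$, and suppose $0\in\Sigma(t_0)$. Move the origin to the stationary point $(0,f_0(0))$, and write $s=-y$. For $t\le t_0$ the positive phase contains the cone $\mathcal K=\{s>K_*|x|\}$ near the origin. Let
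\[\varphi=(s^2-K_*^2|x|^2)(1+As).\]
Since $d\Lambda K_*^2=\lambda$, in $\mathcal K$ we have $\M^-(D^2\varphi)=4\lambda As+O(A^2s^2)$. For large $A$, then, $\M^-(D^2\varphi)\ge\Lambda|\nabla\varphi|$ in $\mathcal K\cap\{s\le s_0\}$. Put
\[\mu(r,t)=\inf_{\mathcal K\cap\{s\le r\}}U(\cdot,t)/\varphi.\]
Hopf's lemma on $\{s=s_0\}$ and the maximum principle give $\mu\ge c>0$. Also $\mu(r,t)\le m(0,r,t)/r^2$, and $\mu$ increases as $r\downarrow0$. By \eqref{Sigma} and monotone convergence, $\mu(0^+,t)<\infty$ for almost every $t\le t_0$. We claim that at these times
\begin{equation}\label{cone}
f(x,t)=-K_*|x|+o(|x|).
\end{equation}
Otherwise $f(x_j,t)\ge(\ep-K_*)r_j$ for some $\ep>0$ and some $x_j$ with $r_j=|x_j|\to0$. The function $v=U-\mu(2r_j,t)\varphi$ is a nonnegative supersolution in $\mathcal K\cap\{s<2r_j\}$. The point $(x_j,-K_*r_j)$ has depth at least $\ep r_j$, and $\varphi$ vanishes there. So $v\ge c(\ep)r_j^2$ in a ball of radius $c(\ep)r_j$ inside $\mathcal K$ near that point. The weak Harnack inequality and Hopf's lemma give $v\ge c(\ep)\varphi$ on $\mathcal K\cap\{s=r_j\}$, and hence for $s\le r_j$. Thus $\mu(r_j,t)\ge\mu(2r_j,t)+c(\ep)$ for all $j$, which is impossible. This proves \eqref{cone}.

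In the two phase case the reflected argument gives $f(x,t)=K_*|x|+o(|x|)$ for almost every $t$, a contradiction. In the one phase case, take $t_1<t_2$ with \eqref{cone} valid at $t_2$. We have
\[f(x,t_1)\ge-K_*|x|\ge-K_*\Big(\frac r2+\frac{|x|^2}{2r}\Big),\]
and $m(0,r,\cdot)\ge cr^2$. Lemma \ref{speed} gives $f(x,t_2)\ge-K_*r+cr(t_2-t_1)$ on $|x|=r$. This contradicts \eqref{cone}.\qed

\section{Comments on the assumptions, and open questions}

\subsection{The Lipschitz assumption}
Part (i) of Theorem \ref{main} covers uniformly continuous data, but our regularity results do not. The cone of directions \eqref{mono} is used throughout, most seriously in Section \ref{sec:anc}. We do not know whether a graph that is only continuous can develop singularities away from its initial position.

\subsection{Translation invariance}
We compare $U$ with its translates at every step. Operators that depend on $X$ would require a new argument, already for the preservation of the Lipschitz bound.

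\subsection{Some questions}
The criterion \eqref{Sigma} involves the solution. Is there an equivalent condition on $f_0$ alone that decides whether a point waits? A natural candidate is the convergence of $\int_0m(x,r,0)\,r^{-3}dr$.

The slope $K_*$ is optimal for the class of problems in Theorem \ref{main}, because of a one phase example. What is the optimal slope for the two phase problem with $F_1=F_2=\Delta$? By Theorem \ref{main} and Section \ref{sec:ex}, it is finite and at least $1/\sqrt d$.

\end{document}
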